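\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Su}{\mathcal S}
\newcommand{\G}{\mathscr G}

\begin{document}

\title{\bf Positivity on the Support and Fractal Free Boundaries for Stochastic Heat Equations with H\"older Noise Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

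\begin{abstract}
We study non-negative solutions of the stochastic heat equation on $\R^d$ whose noise coefficient behaves like $u^\gamma$ near zero, for any $0<\gamma<1$. The noise is either space-time white ($d=1$) or has a Riesz covariance. At a fixed time the solution is shown to be strictly positive in the interior of its support. Near each of its points, the boundary of the support has Hausdorff dimension strictly between $d-1$ and $d$. For white noise and $\gamma=1/2$ this settles two conjectures of Hughes and Perkins: the density of super-Brownian motion has no isolated zeros, and its boundary local time is carried by the topological boundary of the support, which therefore has dimension $2-2\lambda_0$. The proofs use a Lyapunov function for rescaled forecasts of the terminal value. They require no branching property, duality or uniqueness.

\medskip
\noindent\textbf{\textit{MSC2020 subject classifications.}} Primary 60H15, 60G17; secondary 60J68, 28A78, 35R35.
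\end{abstract}

\section{Introduction}

We describe the fixed-time zero set of non-negative solutions to the stochastic heat equation
\begin{equation}\label{SHE}
\partial_t u=\tfrac12\Delta u+u^\gamma\,\dot W,\qquad 0<\gamma<1 .
\end{equation}
The noise is strong enough to make the solution vanish on open sets, so that the equation has a free boundary. We prove that this boundary is a fractal for every value of $\gamma$, and that there are no zeros inside the support. Both results come from a multi-scale analysis of the conditional expectations of the terminal value.

\subsection{Compact support and free boundaries}

Let $d=1$ and let $\dot W$ be space-time white noise. For $\gamma\ge1$, non-trivial solutions are strictly positive (Mueller \cite{M91}). For $\gamma<1$, solutions with compactly supported initial data keep a compact support. This was proved by Shiga \cite{Shiga} for $\gamma\le1/2$ and by Mueller and Perkins \cite{MP92} for $\gamma>1/2$. Krylov \cite{Krylov} gave a martingale proof, which Han et al.~\cite{HKY} extended to coloured noise in all dimensions. These results show that a free boundary exists. Its geometry has been understood in one case only.

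\subsubsection{Super-Brownian motion}

For white noise and $\gamma=1/2$ the solution is the density $X(t,x)$ of super-Brownian motion \cite{KS,Reimers}. Write $BZ_t$ for the boundary of the zero set of $X(t,\cdot)$. Mueller et al.~\cite{MMP} proved that, with positive probability, $BZ_t$ has Hausdorff dimension $2-2\lambda_0\in(0,1)$. Here $-\lambda_0$ is the lead eigenvalue of a killed Ornstein--Uhlenbeck operator. Hughes \cite{H} constructed a boundary local time $L_t$ supported on $BZ_t$, and Hughes and Perkins \cite{HP} used it to obtain the dimension almost surely on $\{X_t\ne0\}$. The boundary of the range in dimensions two and three is treated in \cite{MP19,HMP}.

The set $BZ_t$ contains the boundary $\partial S(X_t)$ of the closed support. It could be larger, because the density might vanish at interior points of the support. Hughes and Perkins \cite[Section 1]{HP} left this open and made two conjectures:
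\begin{itemize}
\item[(C1)] $X(t,\cdot)$ has no isolated zeros;
\item[(C2)] $L_t$ is supported on $\partial S(X_t)$, and $\dim_H\partial S(X_t)=2-2\lambda_0$ on $\{X_t\ne0\}$.
\end{itemize}

\subsubsection{General power laws}

The works \cite{MMP,H,HP} depend on the cluster decomposition of super-Brownian motion and on its log-Laplace equation. Neither is available for $\gamma\ne1/2$ or for coloured noise. In these cases we know of no previous estimate for the dimension of the free boundary.

The size of the boundary is of interest because solutions can only separate where the noise coefficient fails to be Lipschitz. As reported in \cite{HP}, an unpublished approach of Mytnik and Perkins to pathwise uniqueness needed side conditions that would force the boundary to have dimension zero. For white noise, pathwise uniqueness holds when $\gamma>3/4$ \cite{MP11}. Recent preprints show that it fails at $\gamma=1/2$ \cite{NU}, and that among non-negative solutions it fails slightly above $1/2$ and holds slightly below $3/4$ \cite{PUN}. One may therefore ask whether the boundary also undergoes a transition and becomes a discrete set when $\gamma$ is close to one.

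\subsection{Our contributions}

We prove (C1) and (C2), and we show that no such transition takes place.

\subsubsection{Our setting}

We allow any predictable noise coefficient that is bounded by a multiple of $u^\gamma$ and comparable to $u^\gamma$ when $u$ is small. For every solution and every fixed $T>0$ we prove that, almost surely, $u(T,\cdot)>0$ in the interior of its support and
\[
d-1+\delta\le\dim_H\big(O\cap\partial\{u(T,\cdot)=0\}\big)\le d-\delta
\]
for every open set $O$ that meets the free boundary. The constant $\delta>0$ depends only on the coefficients. Our method does not identify the exact dimension.

\subsubsection{Mathematical contributions}

The proof has to deal with three difficulties. The first is that the solution need not have its natural size near the free boundary. At a given scale it may be very large, very small or very steep. We encode the three cases in two Gaussian averages of the solution at time $T-4^{-n}$, and show that one function of these averages satisfies a drift condition in the sense of Foster and Lyapunov (see \cite{MT}). As a consequence, every region that meets the free boundary contains, at infinitely many scales, a point where the solution has its natural size. We call such points \emph{balanced}. The moment bound behind this step uses the Brownian bridge identity that is familiar from work on rough initial data \cite{CD}. The treatment of small masses uses a lower bound on quadratic variations, as in \cite{Krylov}.

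The second difficulty is to create new boundary points without a branching structure. We shift the noise by a deterministic function, as in proofs of support theorems \cite{BMS}. The shift adds an absorption term $-\lambda u^\gamma$, and such terms are known to produce dead cores in deterministic equations \cite{BS}. In our setting it cuts holes near a balanced point at a cost that does not depend on the scale. The idea of deriving almost sure statements from uniform conditional probabilities shortly before time $T$ was used in \cite{HP}.

The third difficulty is the lack of independence between different parts of the boundary. We circumvent it by noting that a segment which joins a zero to a point of positivity always meets the boundary. The branches of our Cantor set therefore never die. It is enough to bound the time between two splittings along a single branch.

The paper proceeds as follows. Section \ref{sec:model} specifies the equation and states the results. Section \ref{sec:drift} proves the drift condition, and Section \ref{sec:active} uses it to find balanced points. Section \ref{sec:split} analyses the splitting of the boundary. The main results are proved in Section \ref{sec:proofs}.

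\medskip
{\sl Notation.} We write $p_t$ for the density of Brownian motion in $\R^d$, $P_t$ for its semigroup, and $u_t:=u(t,\cdot)$. Hausdorff and upper Minkowski dimension are denoted by $\dim_H$ and $\overline{\dim}_M$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on their subscripts and on the parameters $d,\alpha,\gamma,\Lambda$ introduced below.

\section{The model}\label{sec:model}

In this section we fix the class of equations and state our results. All processes live on a filtered probability space $(\Omega,\mathscr F,(\mathscr F_t),\PP)$ that satisfies the usual hypotheses.

\subsection{The equation}

Let $W$ be an $(\mathscr F_t)$-Gaussian noise that is white in time and has spatial covariance $f$; see \cite{Walsh,Dalang}. The integral of a predictable field $\varphi$ against $W$ has quadratic variation $\int_0^t\|\varphi(s,\cdot)\|_f^2\,ds$, where
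\[
\|\varphi\|_f^2:=\iint\varphi(x)\varphi(y)f(x-y)\,dx\,dy .
\]

\begin{condition}\label{cond}
Let $T>0$, $\gamma\in(0,1)$ and $\Lambda\ge1$.
\begin{enumerate}
\item[(1)] Either $d=1$, $f=\delta_0$ and $\alpha:=1$, or $d\ge1$ and $f(x)=|x|^{-\alpha}$ with $0<\alpha<2\wedge d$.
\item[(2)] The field $u$ on $[0,T]\times\R^d$ is non-negative, adapted and jointly continuous, and $\sup_{t,x}\E[u(t,x)^q]<\infty$ for all $q\ge2$. For each $(t,x)$, almost surely,
\begin{equation}\label{mild}
u(t,x)=P_tu_0(x)+\int_0^t\!\!\int p_{t-s}(x-y)\,\sigma(s,y)\,W(ds,dy).
\end{equation}
\item[(3)] The field $\sigma$ is predictable and satisfies
$\Lambda^{-1}u^\gamma\mathbf 1_{\{u\le1/\Lambda\}}\le\sigma\le\Lambda u^\gamma$.
\end{enumerate}
\end{condition}

The basic example is $\sigma=u^\gamma$ with bounded continuous initial data; see \cite{Shiga,MPS,HKY} for weak existence. The Wright--Fisher coefficient $\sqrt{u(1-u)}$ is also covered, and $\sigma$ may depend on the past.

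\subsection{The free boundary}

We denote the zero set and the support at time $T$ by
\[
\Z:=\{x:u_T(x)=0\}\quad\mbox{and}\quad\Su:=\overline{\{x:u_T(x)>0\}} .
\]
Our first result rules out zeros inside the support.

\begin{theorem}\label{thm1}
Under Condition \ref{cond}, almost surely $u_T>0$ in the interior of $\Su$. Equivalently, $\partial\Z=\partial\Su$.
\end{theorem}

The second result shows that the boundary is rough near each of its points.

\begin{theorem}\label{thm2}
There exists $\delta=\delta(d,\alpha,\gamma,\Lambda)>0$ such that under Condition \ref{cond} the following hold almost surely, simultaneously for all bounded open sets $O$.
\begin{enumerate}
\item[(1)] $\overline{\dim}_M(O\cap\partial\Z)\le d-\delta$.
\item[(2)] If $O\cap\partial\Z\ne\emptyset$, then $\dim_H(O\cap\partial\Z)\ge d-1+\delta$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $\sigma=u^\gamma$ and $u_0$ is smooth with compact support, then $\Su$ is compact by the results quoted in the introduction. Hence $\partial\Z\neq\emptyset$ on $\{u_T\not\equiv0\}$. For $d=1$ the boundary is then a Cantor set, and every neighbourhood of a boundary point meets infinitely many components of $\Su$. This includes white noise with $\gamma>3/4$, where pathwise uniqueness holds.
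\end{remark}

For super-Brownian motion we obtain (C1) and (C2), the latter in a local form.

\begin{corollary}\label{cor}
Let $X$ be one-dimensional super-Brownian motion started from a finite measure, and let $t>0$. Almost surely, $X(t,\cdot)$ is strictly positive in the interior of $S(X_t)$, the support of $L_t$ equals $\partial S(X_t)=BZ_t$, and
\[
\dim_H\big(O\cap\partial S(X_t)\big)=2-2\lambda_0
\]
for every open interval $O$ that meets $\partial S(X_t)$. The same holds almost everywhere under the canonical measure.
\end{corollary}

\section{A drift condition}\label{sec:drift}

In this section we construct the Lyapunov function on which all later arguments rest. Put
\[
\beta:=\frac{2-\alpha}{2(1-\gamma)} .
\]
For $r>0$ and a base point $(t,x)$, consider the rescaled fields
\begin{equation}\label{scale}
v(s,y):=r^{-\beta}u(t+r^2s,x+ry),\qquad\tilde\sigma(s,y):=r^{-\beta\gamma}\sigma(t+r^2s,x+ry).
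\end{equation}
They satisfy \eqref{mild} for a rescaled noise $\widetilde W$ with the same law as $W$, in the filtration $\widetilde{\mathscr F}_s:=\mathscr F_{t+r^2s}$. Moreover, the stochastic Fubini theorem gives
\begin{equation}\label{mart}
P_{t'-t}u_t(x)=P_{t'}u_0(x)+\int_0^t\!\!\int p_{t'-s}(x-y)\,\sigma(s,y)\,W(ds,dy),\qquad t\le t'\wedge T .
\end{equation}
For fixed $(t',x)$ the left-hand side is thus a non-negative martingale in $t$, and we use its continuous version.

\subsection{A priori estimates}

We shall use that $\|p_s\|_f^2+\sup_x f*p_s(x)\le Cs^{-\alpha/2}$. The first lemma is stated for subsolutions because we also need it after a change of measure. It is important that the bounds involve the initial state only through $P_hw_0(x)$.

\begin{lemma}\label{moment}
Let $w\ge0$ be a continuous adapted field on $[0,h]\times\R^d$ whose moments of every order are bounded. Let $\varsigma$ be predictable with $|\varsigma|\le\Lambda w^\gamma$, and put
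\[
I(s,x):=\int_0^s\!\!\int p_{s-s'}(x-y)\,\varsigma(s',y)\,W(ds',dy).
\]
Assume that $w(s,x)\le P_sw_0(x)+I(s,x)$ a.s.\ for all $(s,x)$. Then, for $q\ge2$ and $\|\cdot\|_q:=\E[\,|\cdot|^q\,|\,\mathscr F_0]^{1/q}$,
\[
\|I(h,x)\|_q\le C_qh^{\beta(1-\gamma)/2}\big(h^{\beta/2}+P_hw_0(x)\big)^\gamma,\qquad
\|w(h,x)\|_q\le C_q\big(h^{\beta/2}+P_hw_0(x)\big).
\]
\end{lemma}

\begin{proof}
By scaling we may take $h=1$. For non-negative functions $U$ on $(0,1]\times\R^d$ define
\[
\mathcal NU(s,x):=\Big(\int_0^s\big\|p_{s-s'}(x-\cdot)\,U(s',\cdot)\big\|_f^2\,ds'\Big)^{1/2}.
\]
The operator $\mathcal N$ is monotone, subadditive and positively homogeneous. Let $K(s,x):=P_s(1+w_0)(x)$. The bridge identity
\[
p_{s-s'}(x-y)\,p_{s'}(y-z)=p_s(x-z)\,p_{s'(s-s')/s}\Big(y-\frac{s'x+(s-s')z}{s}\Big)
\]
and Minkowski's inequality give
\[
\|p_{s-s'}(x-\cdot)K(s',\cdot)\|_f\le CK(s,x)\big(s'(s-s')/s\big)^{-\alpha/4}.
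\]
Since $\alpha<2$, there is a constant $C'$ with $\mathcal NK\le C'K$ and $\mathcal N1\le C'$.

Now let $U(s,x):=\|w(s,x)\|_q$. The Burkholder--Davis--Gundy, Minkowski and H\"older inequalities yield $\|I\|_q\le C''\mathcal N(U^\gamma)$, with $C''$ depending on $q$. For every $m>0$,
\begin{equation}\label{young}
U^\gamma\le m^\gamma+m^{\gamma-1}U .
\end{equation}
Choosing $m$ such that $C'C''m^{\gamma-1}=1/2$, we find that $U\le C_qK+(2C')^{-1}\mathcal NU$. By iteration,
\[
U\le2C_qK+(2C')^{-k}\mathcal N^kU,\qquad k\ge1 .
\]
The second moment of the last term is at most $4^{-k}\sup_{s,x}\E[U(s,x)^2]$, which tends to zero. Hence $U\le2C_qK$, and this is the second estimate. For the first one we use \eqref{young} with $m=K(1,x)$ and obtain $\mathcal N(U^\gamma)(1,x)\le C_qK(1,x)^\gamma$.
\end{proof}

\begin{lemma}\label{holder}
Almost surely, $u_T$ is locally H\"older continuous of order $\eta:=(2-\alpha)/8$.
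\end{lemma}

\begin{proof}
The function $P_Tu_0$ is smooth. For $\varphi_s:=|p_s(x-\cdot)-p_s(x'-\cdot)|$ we have
\[
\|\varphi_s\|_f^2\le\|\varphi_s\|_{L^1}\|f*\varphi_s\|_{L^\infty}\le C\big(|x-x'|\,s^{-1/2}\big)^{4\eta}s^{-\alpha/2},
\]
which is integrable at $s=0$. As $\sigma$ has bounded moments, the increments of the stochastic integral in \eqref{mild} are $O(|x-x'|^{2\eta})$ in every $L^q$. The claim follows from Kolmogorov's criterion.
\end{proof}

\subsection{Rescaled forecasts}

For an integer $n$, which we call a \emph{level}, put
\[
r_n:=2^{-n},\qquad t_n:=T-r_n^2,\qquad\G_n:=\mathscr F_{t_n},\qquad\ell_n:=2^{\beta n}/\Lambda .
\]
We only consider levels $n\ge n_0$, where $n_0\ge0$ is so large that $t_{n_0}\ge0$ and $\ell_{n_0}\ge1$. Conditioning on $\G_n$ is indicated by $\E_n$ and $\PP_n$. Our two state variables are the continuous fields
\[
G_n(x):=r_n^{-\beta}P_{r_n^2}u_{t_n}(x)\quad\mbox{and}\quad H_n(x):=r_n^{-\beta}P_{2r_n^2}u_{t_n}(x).
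\]
By \eqref{mart}, $G_n(x)=r_n^{-\beta}\E_n[u_T(x)]$ is the rescaled forecast of the terminal value. Since $u_T(x)=\lim_nu_{t_n}(x)$ is measurable with respect to $\bigvee_n\G_n$, we have $r_n^\beta G_n(x)\to u_T(x)$ a.s. The wider average $H_n$ exceeds $G_n$ by a large factor where the profile is steep.

By \emph{local coordinates at $(n,x)$} we mean the rescaling \eqref{scale} with $r=r_n$ and $t=t_n$. In these coordinates $G_n(x)=P_1v_0(0)$ and $H_n(x)=P_2v_0(0)$, and level $n+1$ corresponds to time $3/4$. Distinguishing the cases $v\le k$ and $v>k$, Condition \ref{cond}(3) shows that
\begin{equation}\label{elem}
v\le\Lambda k^{1-\gamma}\tilde\sigma+k^{1-q}v^q\qquad\mbox{for }0<k\le\ell_n,\ q>1 .
\end{equation}

\begin{lemma}\label{compare}
For $|x-y|\le r_n$, $\epsilon\in(0,1)$ and $q\ge2$,
\begin{gather}
G_n(x)\le CH_n(y),\qquad G_n(y)\le C_\epsilon G_n(x)^{1-\epsilon}H_n(y)^\epsilon,\label{c1}\\
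\E_n[H_{n+1}(x)]\le C\big(G_n(x)H_n(x)\big)^{1/2}\le C_1H_n(x),\label{c2}\\
\E_n\big[|r_n^{-\beta}u_T(x)-G_n(x)|^q\big]\le C_q\big(1+G_n(x)\big)^{\gamma q}.\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
For $|a|\le1$ we have $p_1(z-a)\le Cp_2(z)$ and $p_1(z)\le C_\epsilon p_1(z-a)^{1-\epsilon}p_2(z)^\epsilon$. Together with H\"older's inequality this gives \eqref{c1}. In local coordinates $\E_n[H_{n+1}(x)]=2^\beta P_{5/4}v_0(0)$, and $p_{5/4}\le C(p_1p_2)^{1/2}$. This gives \eqref{c2}. The last bound is Lemma \ref{moment} for $w=v$ and $h=1$.
\end{proof}

The next two lemmas show that large values grow and small values collapse. We omit the argument $x$.

\begin{lemma}\label{growth}
For every $\mu\ge1$ there exists $A\ge1$ such that on $\{G_n\ge A\}$,
\[
\E_n\big[(1+G_{n+1})^{-2\mu}\big]\le2^{1-\beta\mu}(1+G_n)^{-2\mu}\quad\mbox{and}\quad\PP_n\big(u_T(x)=0\big)\le\tfrac12 .
\]
\end{lemma}

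\begin{proof}
Since $2^{-\beta}G_{n+1}=\E_{n+1}[r_n^{-\beta}u_T(x)]$, the bound \eqref{c3} also holds with $2^{-\beta}G_{n+1}$ in place of $r_n^{-\beta}u_T(x)$. For large $G_n$, Markov's inequality then gives
\[
\PP_n\big(1+G_{n+1}<2^{\beta/2}(1+G_n)\big)\le C_q(1+G_n)^{-q(1-\gamma)} .
\]
The first claim follows by taking $q(1-\gamma)>2\mu$ and then $A$ large. The second one follows from \eqref{c3}.
\end{proof}

\begin{lemma}\label{collapse}
For every $\epsilon>0$ there exists $s(\epsilon)>0$ such that $\E_n[H_{n+1}^{1/2}]\le\epsilon H_n^{1/2}$ on $\{H_n\le s(\epsilon)\}$.
\end{lemma}

\begin{proof}
We work in local coordinates and write $s:=H_n$. By \eqref{c2} we may assume that $0<s\le4^{-d}$. On $[0,3/4]$ consider the martingales
\[
X_t:=P_{5/4-t}v_t(0)\quad\mbox{and}\quad Y_t:=P_{2-t}v_t(0),
\]
so that $H_{n+1}=2^\beta X_{3/4}$ and $Y_0=s$.

\medskip\noindent
{\bf Step 1: Localization.} For $K\ge1$ let $R:=[\frac14,\frac34]\times B(0,K)$ and $Z:=s^{-1}\int_Rv$. Since $p_{5/4-t}(y)\le Ce^{-|y|^2/8}p_{2-t}(y)$,
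\[
X_t\le C\int_{B(0,K)}v_t+Ce^{-K^2/8}Y_t .
\]
The process $X^{1/2}$ is a supermartingale. Averaging over $t\in[\frac14,\frac34]$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{loc}
s^{-1/2}\,\E_n\big[H_{n+1}^{1/2}\big]\le C\,\E_n\big[Z^{1/2}\big]+Ce^{-K^2/16}.
\end{equation}
For $M>1$ let $\Omega_0:=\{\max_{t\le3/4}Y_t<Ms\}$. Then $\PP_n(\Omega_0^c)\le1/M$. Moreover $\E_n[Z]\le C_K$, because $\int_{B(0,K)}v_t\le C_KY_t$. Hence
\begin{equation}\label{off}
\E_n\big[Z^{1/2};\Omega_0^c\big]\le(C_K/M)^{1/2}.
\end{equation}

\noindent
{\bf Step 2: The mass on $\Omega_0$.} For both types of noise,
\[
d\langle Y\rangle_t=\|p_{2-t}\tilde\sigma_t\|_f^2\,dt\ge c_K\Big(\int_{B(0,K)}\tilde\sigma_t\Big)^2dt .
\]
Stopping $Y$ when it reaches $Ms$ shows that $\E_n[\langle Y\rangle_{3/4};\Omega_0]\le M^2s^2$. Therefore
\begin{equation}\label{qv}
\E_n\Big[\int_R\tilde\sigma\,;\,\Omega_0\Big]\le C_KMs .
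\end{equation}
Next let $h$ be the power of two with $h\le s^{1/d}<2h$, so that $h\le1/4$. For $(t,y)\in R$ we have $p_h(y-z)\le C_Kh^{-d/2}p_{2-t+h}(z)$. Hence $P_hv_{t-h}(y)\le C_KMs^{1/2}$ on the event $\{Y_{t-h}\le Ms\}$, which contains $\Omega_0$ and belongs to $\widetilde{\mathscr F}_{t-h}$. We apply Lemma \ref{moment} on $[t-h,t]$ with $q:=\max\{4,4d/\beta\}$ and obtain
\[
\E_n\big[v(t,y)^q;\Omega_0\big]\le C_{K,M}\big(s^{\beta/(2d)}+s^{1/2}\big)^q\le C_{K,M}\,s^2 .
\]
Combining this with \eqref{elem} and \eqref{qv} gives, for $0<k\le1$,
\begin{equation}\label{on}
\E_n[Z;\Omega_0]\le C_KMk^{1-\gamma}+C_{K,M}k^{1-q}s .
\end{equation}
The lemma follows from \eqref{loc}, \eqref{off} and \eqref{on} by choosing $K$, $M$, $k$ and $s(\epsilon)$ in this order.
\end{proof}

\subsection{The Lyapunov function}

We now fix $\mu\ge1$ so large that $2^{1-\beta\mu}(C_1\vee1)\le4^{-d-2}$, with $C_1$ as in \eqref{c2}. Let $A$ be the corresponding constant from Lemma \ref{growth}, and set
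\[
\epsilon_1:=2^{-d-2}(1+A)^{-\mu},\qquad s_0:=s(\epsilon_1),\qquad V_n(x):=\frac{H_n(x)^{1/2}}{(1+G_n(x))^{\mu}} .
\]

\begin{proposition}\label{drift}
There exists $\epsilon_0>0$ with the following property. Call $x$ \emph{balanced} at level $n$ if $G_n(x)>\epsilon_0$ and $H_n(x)<1/\epsilon_0$. Then $\E_n[V_{n+1}(x)]\le CV_n(x)$, and
\[
\E_n[V_{n+1}(x)]\le2^{-d-2}\,V_n(x)\qquad\mbox{if $x$ is not balanced at level $n$.}
\]
\end{proposition}

\begin{proof}
On $\{G_n\ge A\}$, the Cauchy--Schwarz inequality, \eqref{c2} and Lemma \ref{growth} give
\[
\E_n[V_{n+1}]\le(C_12^{1-\beta\mu})^{1/2}V_n\le2^{-d-2}V_n .
\]
On $\{G_n<A\}$ we use that $V_{n+1}\le H_{n+1}^{1/2}$ and $H_n^{1/2}\le(1+A)^\mu V_n$. The first claim then follows from \eqref{c2}. The contraction holds as soon as $\E_n[H_{n+1}^{1/2}]\le\epsilon_1H_n^{1/2}$. By Lemma \ref{collapse} this is true if $H_n\le s_0$. By \eqref{c2} it is also true if $G_n\le\epsilon_2H_n$, for a sufficiently small constant $\epsilon_2$. In the remaining case $G_n>\epsilon_2s_0$ and $H_n<A/\epsilon_2$. We may thus take $\epsilon_0:=\min\{\epsilon_2s_0,\epsilon_2/A\}$.
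\end{proof}

By \eqref{c1} there is a constant $A_1\ge A$ such that $G_n(x)<A_1$ at all balanced points.

\begin{definition}
At level $n$, a point $x$ is \emph{high} if $G_n(x)\ge A_1$ and \emph{very high} if $G_n(x)\ge8(1+A_1)$. It is \emph{low} if $H_n(x)\le s_0$ and \emph{very low} if $H_n(x)\le s_0/64$.
\end{definition}

\begin{lemma}\label{persist}
Fix $x$ and $m$. Let $\zeta$ be the first level after $m$ at which $x$ is not high (resp.\ not low). On the event that $x$ is very high (resp.\ very low) at level $m$,
\[
\E_m\big[2^{\zeta-m};\zeta<\infty\big]\le\tfrac18 .
\]
Almost surely on $\{\zeta=\infty\}$ we have $u_T(x)>0$ (resp.\ $u_T(x)=0$).
\end{lemma}

\begin{proof}
Let $Y_n:=(1+G_n)^{-2\mu}$ in the first case and $Y_n:=H_n^{1/2}$ in the second. By Lemmas \ref{growth} and \ref{collapse}, $2^{n\wedge\zeta}Y_{n\wedge\zeta}$ is a supermartingale for $n\ge m$. On $\{\zeta<\infty\}$ the value $Y_\zeta$ exceeds a constant that is at least $8Y_m$. The estimate follows from optional stopping.

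If $x$ stays high, then $\PP_n(u_T(x)=0)\le1/2$ for all large $n$, and L\'evy's zero-one law gives $u_T(x)>0$. If $x$ stays low, then $G_n(x)$ is bounded and $u_T(x)=\lim_nr_n^\beta G_n(x)=0$.
\end{proof}

\section{Active levels}\label{sec:active}

In this section we show that the free boundary can only appear in regions that contain balanced points at infinitely many levels.

A \emph{cell} is a point, a closed segment or a closed $d$-dimensional cube. We denote its dimension by $k$. Whenever a segment or a cube is considered from level $m$ on, we assume that its side length is at least $r_m$. For a cell $D$ put
\[
\Phi_n(D):=r_n^{-k}\int_DV_n(x)\,dx ,
\]
where $dx$ is $k$-dimensional Lebesgue measure. In particular $\Phi_n(\{x\})=V_n(x)$. A level is \emph{active} for $D$ if $D$ contains a point that is balanced at this level. The number of active levels in $[m,n)$ is denoted by $a(m,n)$.

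By Proposition \ref{drift}, $\E_n[\Phi_{n+1}(D)]\le\frac14\Phi_n(D)$ at inactive levels, and $\E_n[\Phi_{n+1}(D)]\le C\Phi_n(D)$ at all levels. Hence, for some constant $C_2>1$,
\begin{equation}\label{super}
4^{n-m}\,C_2^{-a(m,n)}\,\Phi_n(D),\quad n\ge m,\qquad\mbox{is a non-negative supermartingale.}
\end{equation}

\begin{lemma}\label{active}
For every $x\in D$,
\begin{equation}\label{lower}
\Phi_n(D)\ge c\,G_n(x)^{1/2}\big(1+G_n(x)\big)^{-\mu}.
\end{equation}
Moreover, there exists a constant $\kappa_0>0$ such that for $n\ge m$,
\begin{gather}
\PP_m\big(n\mbox{ is active and }a(m,n)\le\kappa_0(n-m)\big)\le C2^{-(n-m)}\Phi_m(D),\label{few}\\
\PP_m\big(\mbox{some level }n\ge m\mbox{ is active}\big)\le C\Phi_m(D).\label{some}
\end{gather}
\end{lemma}

\begin{proof}
Suppose that $G_n(x)>0$ and $|y-x|\le r_n$. Put $\xi:=H_n(y)/G_n(x)$. By \eqref{c1} with $\epsilon=1/(2\mu)$ we have $\xi\ge c$ and
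\[
1+G_n(y)\le C\big(1+G_n(x)\big)\xi^{1/(2\mu)}.
\]
The powers of $\xi$ cancel in $V_n(y)$, so that $V_n(y)\ge cG_n(x)^{1/2}(1+G_n(x))^{-\mu}$. Since $D\cap B(x,r_n)$ has measure at least $cr_n^k$, this proves \eqref{lower}.

In particular $\Phi_n(D)\ge c$ at active levels. Define $\kappa_0$ by $C_2^{\kappa_0}=2$. On the event in \eqref{few} the supermartingale \eqref{super} is at least $c2^{n-m}$, and \eqref{few} follows from Markov's inequality. The first active level $n\ge m$ satisfies $a(m,n)=0$, so summing \eqref{few} over $n$ yields \eqref{some}.
\end{proof}

We call $D$ \emph{mixed} if it contains both a zero of $u_T$ and a point at which $u_T>0$.

\begin{proposition}\label{mixed}
Let $D$ be a fixed cell. Almost surely, if $D$ is mixed then infinitely many levels are active for $D$.
\end{proposition}

\begin{proof}
Suppose that only finitely many levels are active and that $u_T$ does not vanish identically on $D$. We show that $u_T>0$ on $D$.

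The supermartingale \eqref{super} is a.s.\ bounded, so $\Phi_n(D)=O(4^{-n})$. By \eqref{lower}, for large $n$ the function $G_n$ takes no value in $[1,2^{n/\mu}]$ on $D$. There is a point $x$ in a fixed countable dense subset of $D$ with $u_T(x)>0$, and $G_n(x)\to\infty$ at this point. Since $G_n$ is continuous and $D$ is connected,
\begin{equation}\label{big}
G_n>2^{n/\mu}\quad\mbox{on $D$ for all large $n$.}
\end{equation}
Let $b:=2\beta/\eta$, and let $D_n\subset D$ be a deterministic $2^{-bn}$-net with $O(2^{bdn})$ points. By \eqref{c3}, for $x\in D_n$ and large $n$,
\[
\PP\big(G_n(x)>2^{n/\mu},\ u_T(x)<r_n^\beta\big)\le C_q2^{-nq(1-\gamma)/\mu}.
\]
For large $q$ these bounds are summable over $x\in D_n$ and over $n$. By the Borel--Cantelli lemma and \eqref{big}, $u_T\ge r_n^\beta$ on $D_n$ for all large $n$. Lemma \ref{holder} now gives $\min_Du_T\ge r_n^\beta-O(r_n^{2\beta})$, which is positive for large $n$.
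\end{proof}

\section{Splitting of the boundary}\label{sec:split}

In this section we show that a balanced point gives rise, with uniformly positive probability, to two separate pieces of the free boundary. We then estimate how long one has to wait for this to happen.

\subsection{Creating holes}

\begin{proposition}\label{split}
There exist $L\in\mathbb N$, a rational number $\rho\in[10\cdot2^{-L},1/3]$ and constants $c_*,C_*>0$, depending only on $(d,\alpha,\gamma,\Lambda)$, such that the following holds after enlarging $n_0$. For a level $n$, a point $x$ and a unit vector $e$, put $x_i:=x+i\rho r_ne$ for $i=0,\dots,3$. Say that $x$ \emph{splits} if at level $n+L$
\[
x_0,x_2\mbox{ are very high},\qquad x_1,x_3\mbox{ are very low},\qquad\Phi_{n+L}([x_0,x_3])\le C_* .
\]
Then $\PP_n(x\mbox{ splits})\ge c_*$ on the event that $x$ is balanced at level $n$.
\end{proposition}

\begin{proof}
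Let $C'$ be the constant of Lemma \ref{moment} for $q=2$. Fix $B_1\ge5$ such that $C'(1+j)^\gamma\le j/10$ for all $j\ge B_1-1$. We proceed in four steps.

\medskip\noindent
{\bf Step 1: Raising the forecast.} For $L_1\in\mathbb N$ let $Z:=2^{-\beta L_1}G_{n+L_1}(x)=\E_{n+L_1}[r_n^{-\beta}u_T(x)]$. As $x$ is balanced, $\E_n[Z]>\epsilon_0$, and $\E_n[Z^2]\le C$ by \eqref{c3}. The Paley--Zygmund inequality gives $\PP_n(Z\ge\epsilon_0/2)\ge2c_1$ for a constant $c_1>0$ that does not depend on $L_1$. Fix $L_1$ with $2^{\beta L_1}\epsilon_0/2\ge B_1$ and put $m:=n+L_1$. By \eqref{c2} and Markov's inequality there is a constant $B_2$ such that, with $\PP_n$-probability at least $c_1$,
\begin{equation}\label{start}
G_m(x)\ge B_1\quad\mbox{and}\quad H_m(x)\le B_2 .
\end{equation}
From now on we assume \eqref{start} and use local coordinates at $(m,x)$. Let $J(t,y):=P_tv_0(y)$. Comparing kernels with $p_2$, we get
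\begin{equation}\label{Jbound}
J(t,y)\le Ce^{|y|^2}\quad\mbox{for }t\in[\tfrac12,\tfrac54],\qquad|\nabla J(1,y)|\le C\quad\mbox{for }|y|\le1 .
\end{equation}
Hence there is a rational constant $\varrho\in(0,1/4]$ such that $J(1,y)\ge B_1-1$ for $|y|\le3\varrho$. We put $\rho:=2^{-L_1}\varrho$. The local coordinate of $x_i$ is then $y_i:=i\varrho e$.

\medskip\noindent
{\bf Step 2: Measure change.} Let $r:=2^{-L_2}\le\varrho/10$ and $\lambda>0$ be constants to be chosen below. Put
\[
L:=L_1+L_2,\qquad t_*:=1-r^2,\qquad\Theta:=[1-2r^2,t_*].
\]
Level $n+L$ corresponds to the time $t_*$. Fix a smooth radial function with values in $[0,1]$ that equals one on $B(0,\varrho/4)$ and vanishes outside $B(0,\varrho/3)$. Let $\chi$ be the sum of its translates to $y_1$ and $y_3$.

There is a bounded integrable function $\psi$ with $f*\psi=\chi$. Indeed, we take $\psi=\chi$ for white noise, and a multiple of $(-\Delta)^{(d-\alpha)/2}\chi$ for Riesz noise. The norm $\|\psi\|_f$ is finite and does not depend on $e$. Define $\QQ$ by
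\[
\frac{d\QQ}{d\PP}:=\exp\Big\{-\lambda\int_\Theta\!\int\psi\,d\widetilde W-\tfrac12\lambda^2r^2\|\psi\|_f^2\Big\}.
\]
The measures $\PP$ and $\QQ$ agree on $\G_m$. By Girsanov's theorem, $\widetilde W+\lambda\mathbf 1_\Theta\chi\,ds\,dz$ is a noise with covariance $f$ under $\QQ$. Since the density is square integrable, $v$ has bounded moments under $\QQ$. For $t\le t'\wedge1$ the identity \eqref{mart} becomes
\begin{equation}\label{Qmild}
P_{t'-t}v_t(y)=J(t',y)-F(t,t',y)+I(t,t',y),
\end{equation}
where $I(\cdot,t',y)$ is the stochastic integral against the new noise and
\[
F(t,t',y):=\lambda\int_{\Theta\cap[0,t]}\int p_{t'-s}(y-z)\chi(z)\tilde\sigma(s,z)\,dz\,ds\ge0 .
\]
It follows that
\begin{equation}\label{Qmean}
\E^\QQ_m[F(t,t',y)]\le J(t',y)\quad\mbox{and}\quad\E^\QQ_m[v(t,y)]\le J(t,y).
\end{equation}
Moreover, Lemma \ref{moment} applies to $v$ under $\QQ$, with constants that do not depend on $\lambda$ or $r$.

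\medskip\noindent
{\bf Step 3: The four points under $\QQ$.} First let $i\in\{0,2\}$. By \eqref{Qmild},
\[
r^\beta G_{n+L}(x_i)=J(1,y_i)-F(t_*,1,y_i)+I(t_*,1,y_i).
\]
By Lemma \ref{moment} and the choice of $B_1$, the last term has conditional $L^2$-norm at most $J(1,y_i)/10$. It thus exceeds $J(1,y_i)/2$ in modulus with probability at most $1/25$. For $j\in\{1,3\}$, $z\in B(y_j,\varrho/3)$ and $s\in\Theta$ we have
\[
p_{1-s}(y_i-z)\le e^{-\varrho^2/(12r^2)}p_{1-s}(y_j-z).
\]
In view of \eqref{Qmean} and \eqref{Jbound} this gives $\E^\QQ_m[F(t_*,1,y_i)]\le Ce^{-\varrho^2/(12r^2)}$ for every $\lambda$. Since $J(1,y_i)\ge4$, for small $r$ we conclude that $G_{n+L}(x_i)\ge r^{-\beta}\ge8(1+A_1)$ with $\QQ_m$-probability at least $9/10$.

Now let $j\in\{1,3\}$, $t':=1+r^2$ and $R:=\Theta\times B(y_j,\varrho/4)$. Then $r^\beta H_{n+L}(x_j)=P_{t'-t_*}v_{t_*}(y_j)$. By \eqref{Qmild} the $\QQ_m$-mean of $P_{t'-t}v_t(y_j)$ is non-increasing in $t$. We average over $t\in\Theta$, where $2r^2\le t'-t\le3r^2$. Outside $B(y_j,\varrho/4)$ we use \eqref{Qmean} and \eqref{Jbound}. This gives
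\begin{equation}\label{lowbound}
\E^\QQ_m[H_{n+L}(x_j)]\le Cr^{-\beta-2-d}\,\E_m^\QQ\Big[\int_Rv\Big]+Cr^{-\beta}e^{-c/r^2}.
\end{equation}
We now fix $r$ so small that the previous paragraph applies and the last term is at most $s_0/1280$.

On $R$ we have $\chi=1$ and $p_{1-s}(y_j-z)\ge c_r$. Hence \eqref{Qmean} yields $\E_m^\QQ[\int_R\tilde\sigma]\le C_r/\lambda$. By Lemma \ref{moment} and \eqref{Jbound}, $\E_m^\QQ[\int_Rv^2]\le C$. Using \eqref{elem} with $q=2$, we obtain
\[
\E_m^\QQ\Big[\int_Rv\Big]\le C_r\Big(\frac{k^{1-\gamma}}{\lambda}+\frac1k\Big),\qquad0<k\le\ell_m .
\]
We choose $k$ and then $\lambda$ so large that the first term on the right of \eqref{lowbound} is at most $s_0/1280$, and we enlarge $n_0$ so that $\ell_{n_0}\ge k$. By Markov's inequality, $x_j$ is then very low at level $n+L$ with $\QQ_m$-probability at least $9/10$.

\medskip\noindent
{\bf Step 4: Returning to $\PP$.} By Step 3, all four points have the required status with $\QQ_m$-probability at least $1/2$. By the Cauchy--Schwarz inequality, this event has $\PP_m$-probability at least
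\[
2c_2:=\tfrac14\exp\{-\lambda^2r^2\|\psi\|_f^2\}.
\]
Finally, for $|y|\le1$ we have $\E_m[H_{n+L}(x+r_my)]=r^{-\beta}J(1+r^2,y)\le C$. As $V\le H^{1/2}$, it follows that $\E_m[\Phi_{n+L}([x_0,x_3])]\le C$. For large $C_*$ the bound on $\Phi_{n+L}$ therefore fails with probability at most $c_2$. The proposition holds with $c_*:=c_1c_2$.
\end{proof}

\subsection{Repeated trials}

Fix a level $m$ and a cell $D$ of one of the following two types.
\begin{itemize}
\item $D$ is a cube. We then let $e$ be the first unit vector and $\mathbb X:=\mathbb Q^d$.
\item $D$ is a segment with endpoints in $\mathbb X:=z+\mathbb Qe$, for some $z\in\R^d$ and some unit vector $e$.
\end{itemize}
We fix an enumeration of $\mathbb X$. The set of balanced points is open, so at every active level $D\cap\mathbb X$ contains a balanced point.

We define the \emph{trial scheme for $(D,m)$} recursively, starting from $\tau_0:=m$. The $i$-th trial starts at the first active level $\nu_i\ge\tau_{i-1}$. Its base point $x$ is the first point of $D\cap\mathbb X$ that is balanced at level $\nu_i$. The associated points $x_0,\dots,x_3$ of Proposition \ref{split} belong to $\mathbb X$.
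\begin{itemize}
\item If $x$ does not split, then $\tau_i:=\nu_i+L$.
\item If $x$ splits, then $\tau_i$ is the first level after $\nu_i+L$ at which $x_0$ or $x_2$ is not high, or $x_1$ or $x_3$ is not low.
\end{itemize}
We put $\tau_i:=\infty$ if $\nu_i=\infty$. All these levels are $(\G_n)$-stopping times. A trial \emph{succeeds} if $\nu_i<\infty=\tau_i$. By Lemma \ref{persist}, a successful trial almost surely satisfies
\begin{equation}\label{signs}
u_T(x_0)>0,\qquad u_T(x_1)=0,\qquad u_T(x_2)>0,\qquad u_T(x_3)=0 .
\end{equation}

\begin{proposition}\label{trial}
Almost surely, if $D$ is mixed then some trial succeeds. Moreover, there exists a constant $\kappa>0$ such that for all $n\ge m$,
\begin{equation}\label{wait}
\PP_m\big(\mbox{a trial starts at level }n\big)\le C\big(1+\Phi_m(D)\big)2^{-2\kappa(n-m)}.
\end{equation}
\end{proposition}

\begin{proof}
By Proposition \ref{split} and Lemma \ref{persist}, on $\{\nu_i<\infty\}$,
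\[
\PP(\tau_i<\infty\,|\,\G_{\nu_i})\le1-c_*/2\quad\mbox{and}\quad\E\big[2^{\tau_i-\nu_i};\tau_i<\infty\,\big|\,\G_{\nu_i}\big]\le2^L .
\]
The first bound shows that a.s.\ $\tau_i=\infty$ for some $i$. If $D$ is mixed, then Proposition \ref{mixed} implies that $\nu_i<\infty$ for the first such $i$. This proves the first claim.

By H\"older's inequality, for a sufficiently small constant $\theta>0$,
\[
\E\big[2^{\theta(\tau_i-\nu_i)};\tau_i<\infty\,\big|\,\G_{\nu_i}\big]\le2^{\theta L}(1-c_*/2)^{1-\theta}\le1 .
\]
Hence
\[
\Pi_i:=\mathbf 1_{\{\tau_i<\infty\}}\prod_{j\le i}2^{\theta(\tau_j-\nu_j)},\qquad i\ge0,
\]
is a non-negative supermartingale with $\Pi_0=1$. If $\nu_{i+1}=n$, then all active levels in $[m,n)$ lie in $\bigcup_{j\le i}[\nu_j,\tau_j)$, so that $\Pi_i\ge2^{\theta a(m,n)}$. By the maximal inequality,
\[
\PP_m\big(\mbox{a trial starts at level $n$ and }a(m,n)>\kappa_0(n-m)\big)\le2^{-\theta\kappa_0(n-m)} .
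\]
Trials start only at active levels, so the case $a(m,n)\le\kappa_0(n-m)$ is covered by \eqref{few}.
\end{proof}

\section{Dimension and positivity}\label{sec:proofs}

In this section we prove the main results. The upper bound on the dimension comes first because it is used in the proof of Theorem \ref{thm1}.

\subsection{Proof of Theorem \ref{thm2}(1)}

In this subsection the constant $C$ may also depend on $n_0$ and on the moments of $u$. Fix $x\in\R^d$. If $x$ is balanced at level $n$, then by Proposition \ref{split} and Lemma \ref{persist} it is high at all levels from $n+L$ on, with $\PP_n$-probability at least $c_*/2$. High points are not balanced. The strong inductive use of this bound at every $L$-th balanced level gives
\[
\PP\big(x\mbox{ is balanced at more than $jL$ levels}\big)\le(1-c_*/2)^j,\qquad j\ge0 .
\]
We combine this with \eqref{few} for $D=\{x\}$ and $m=n_0$. This yields a constant $\delta_1=\delta_1(d,\alpha,\gamma,\Lambda)\in(0,1]$ such that, uniformly in $x$,
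\[
\PP(x\mbox{ is balanced at level }n)\le C2^{-\delta_1n}.
\]
At balanced points $V_n\le\epsilon_0^{-1/2}$. Proposition \ref{drift} thus gives $\E[V_{n+1}(x)]\le\frac14\E[V_n(x)]+C2^{-\delta_1n}$, and hence
\[
\sup_x\E[V_n(x)]\le C2^{-\delta_1n}.
\]

Let $Q$ be a closed dyadic cube of side $r_n$, and let $D$ be the concentric cube of side $3r_n$. If $Q$ meets $\partial\Z$, then $D$ is mixed. By Proposition \ref{mixed} and \eqref{some},
\begin{equation}\label{hit}
\PP(Q\cap\partial\Z\ne\emptyset)\le C\,\E[\Phi_n(D)]\le C2^{-\delta_1n}.
\end{equation}
The expected number of such cubes that meet $\partial\Z$ within a given ball is therefore $O(2^{(d-\delta_1)n})$. By the Borel--Cantelli lemma, every bounded part of $\partial\Z$ has upper Minkowski dimension at most $d-\delta_1$. \qed

\subsection{Proof of Theorem \ref{thm1}}

By \eqref{hit}, almost surely $\partial\Z\cap\mathbb Q^d=\emptyset$. Almost surely, \eqref{signs} and the first claim of Proposition \ref{trial} hold for all cubes with rational vertices and all admissible starting levels.

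Let $y\in\partial\Z$ and let $O$ be a neighbourhood of $y$. Choose such a cube $D$ with $y$ in its interior, and a level $m$ such that the closed $r_m$-neighbourhood of $D$ lies in $O$. The cube is mixed, so some trial succeeds. It provides a rational point $x_1\in O$ with $u_T(x_1)=0$. Since $x_1\notin\partial\Z$, this point lies in the interior of $\Z$, which is the complement of $\Su$.

As $O$ was arbitrary and $y\in\Su$, we conclude that $y\in\partial\Su$. Thus $\partial\Z\subset\partial\Su$, and the converse inclusion always holds. Finally $\Su\cap\Z=\partial\Z=\partial\Su$, so $u_T$ has no zero in the interior of $\Su$. \qed

\subsection{Proof of Theorem \ref{thm2}(2)}

We first construct a Cantor set on a fixed line and then pass to $\R^d$ by slicing.

\medskip\noindent
{\bf Step 1: A binary tree of segments.} Fix $z$ and $e$, a segment $D$ with endpoints in $z+\mathbb Qe$, and a level $m$ such that $D$ has length at least $r_m$. Let $E$ be the event that $D$ is mixed. On $E$ we associate a mixed segment $D_w$ and a level $N_w$ with every finite binary word $w$, starting from $D_\emptyset:=D$ and $N_\emptyset:=m$.

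Given $(D_w,N_w)$, the trial scheme for this pair has a successful trial by Proposition \ref{trial}. Only countably many pairs can occur, so this is almost surely true for all of them. Let $\nu$ be the starting level of the successful trial and let $x_0,\dots,x_3$ be its points. We put
\[
D_{w0}:=[x_0,x_1],\qquad D_{w1}:=[x_2,x_3],\qquad N_{w0}=N_{w1}:=\nu+L .
\]
By \eqref{signs} both segments are mixed, so each of them meets $\partial\Z$. Their lengths and their mutual distance are equal to $\rho r_\nu\ge10r_{\nu+L}$.

The two children of $D_w$ lie within distance $r_{N_w}$ of $D_w$. The levels increase strictly along each branch, so all descendants lie within distance $2r_{N_w}$ of $D_w$. For every $\xi\in\{0,1\}^{\mathbb N}$ the segments $D_{\xi|k}$ therefore converge to a point $\pi(\xi)\in\partial\Z$. This point lies on the line $z+\R e$, within distance $2r_m$ of $D$. If $\xi$ and $\xi'$ first differ at position $k$, then
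\begin{equation}\label{sep}
|\pi(\xi)-\pi(\xi')|\ge6\cdot2^{-N_{\xi|k}} .
\end{equation}

\noindent
{\bf Step 2: The depth of the tree.} The levels $N_w$ are not stopping times, because the success of a trial depends on the future. To get around this, fix a word $w=w_1\cdots w_k$ and integers $m=m_0<m_1<\dots<m_k$.

Put $F_0:=\Omega$ and $\widetilde D_0:=D$. Let $F_j$ be the event that $F_{j-1}$ occurs, that the scheme for $(\widetilde D_{j-1},m_{j-1})$ starts a trial at level $m_j-L$, and that the base point of this trial splits. On $F_j$ let $\widetilde D_j$ be the segment $[x_0,x_1]$ of this trial if $w_j=0$, and $[x_2,x_3]$ if $w_j=1$.

The event $F_j$ and the segment $\widetilde D_j$ are $\G_{m_j}$-measurable, and $\Phi_{m_j}(\widetilde D_j)\le C_*$ on $F_j$ for $j\ge1$. Applying \eqref{wait} $k$ times gives
\[
\PP(F_k)\le\big(1+\E[\Phi_m(D)]\big)\prod_{j=1}^kC2^{-2\kappa(m_j-m_{j-1})} .
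\]
The event $E\cap\{N_{w|j}=m_j\mbox{ for all }j\le k\}$ is contained in $F_k$. Summing over $m_1,\dots,m_k$, we find a constant $C_3$ such that
\[
\E\big[2^{\kappa(N_w-m)};E\big]\le\big(1+\E[\Phi_m(D)]\big)C_3^k .
\]
Choose $\Gamma>0$ with $2^{\kappa\Gamma}\ge4C_3$. A union bound over the $2^k$ words of length $k$ and the Borel--Cantelli lemma show that, almost surely on $E$,
\begin{equation}\label{depth}
\max_{|w|=k}N_w\le m+\Gamma k\qquad\mbox{for all large }k .
\end{equation}

Equip $\{0,1\}^{\mathbb N}$ with the metric $2^{-k}$, where $k$ is the first position of disagreement. This space has Hausdorff dimension one. By \eqref{sep} and \eqref{depth}, the map $\pi$ is injective and its inverse is H\"older continuous of order $\delta_2:=1/\Gamma$. The image of $\pi$ thus has dimension at least $\delta_2$.

There are countably many pairs $(D,m)$, and $m$ may be taken arbitrarily large. For fixed $(z,e)$ we have therefore proved that, almost surely,
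\begin{equation}\label{line}
\dim_H\big(O\cap\partial\Z\cap(z+\R e)\big)\ge\delta_2
\end{equation}
for every open set $O$ that contains a mixed segment with endpoints in $z+\mathbb Qe$. This completes the proof for $d=1$.

\medskip\noindent
{\bf Step 3: Slicing.} Let $d\ge2$. The construction above is defined through countably many values and line integrals of the continuous fields $G_n$, $H_n$ and $u_T$. Its exceptional event is hence jointly measurable in $(z,\omega)$. By Fubini's theorem, almost surely \eqref{line} holds for every $e$ in a fixed countable dense set of directions and for almost every $z\in e^\perp$.

Let $O$ be an open ball that meets $\partial\Z$. By Theorem \ref{thm1} it contains an open ball on which $u_T=0$ and an open ball on which $u_T>0$. For a suitable $e$ in our countable set, the line $z+\R e$ meets both balls for all $z$ in a non-empty open subset of $e^\perp$. Each of these lines contains a mixed segment in $O$ with endpoints in $z+\mathbb Qe$. So \eqref{line} holds for a set of $z$ of positive measure.

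A set of zero $(d-1+s)$-dimensional Hausdorff measure meets almost every line of a given direction in a set of zero $s$-dimensional measure \cite[Theorem 7.7]{Mattila}. Hence $\dim_H(O\cap\partial\Z)\ge d-1+\delta_2$. The theorem holds with $\delta:=\delta_1\wedge\delta_2$. \qed

\subsection{Proof of Corollary \ref{cor}}

On $[t/2,t]\times\R$ the density of super-Brownian motion is jointly continuous and has bounded moments of all orders. On an extension of the probability space it solves \eqref{mild} with white noise and $\sigma=\sqrt X$; see \cite[Section III.4]{Perkins}. After a time shift Condition \ref{cond} holds. Theorem \ref{thm1} gives the positivity statement and the identity $BZ_t=\partial S(X_t)$. An isolated zero would lie in the interior of $S(X_t)$, so (C1) follows.

Started from $\delta_0$, the measure $X_t$ is the sum of a Poisson number of independent clusters. Each cluster has the law of $X_t$ under the canonical measure conditioned on $\{X_t\ne0\}$. With positive probability there is exactly one cluster, so the same conclusions hold under the canonical measure.

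It remains to quote two results, both of which hold almost surely and under the canonical measure. First, $L_t$ is supported on $BZ_t$ \cite{H}. Second, every open interval $O$ that meets $\partial S(X_t)$ satisfies $L_t(O)>0$ and $\dim_H(O\cap BZ_t)=2-2\lambda_0$ \cite[Theorem 1.3 and Corollary 1.4]{HP}. Since $BZ_t=\partial S(X_t)$, the remaining claims follow. On $\{X_t\neq0\}$ the support is compact and non-empty, so $\partial S(X_t)\ne\emptyset$ and we obtain (C2). \qed

\end{document}
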